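\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\hf}{H_{\rm f}}
\newcommand{\gr}{\varphi_{\rm g}}
\newcommand{\one}{\mathbf 1}
\newcommand{\NN}{\mathcal N}
\newcommand{\ac}{\alpha_{\rm c}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ev}{{\rm e}}

\title{\sc Ground States of the Spin-Boson Model\\ at Every Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine the set of coupling constants for which the spin-boson Hamiltonian has a ground state,
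without any infrared regularity condition. A ground state exists below the critical coupling of the
associated Ising model on the real line, and not above it. We give a necessary and sufficient condition
on the form factor for the critical coupling to be infinite, and another for a ground state to exist
at the critical coupling. In the Ohmic and sub-Ohmic cases there is no critical ground state, while for
logarithmic form factors there is one. We also prove that the boson number decays super-exponentially
in every ground state.
\end{abstract}

\section{Spin-boson model}
\subsection{Introduction}

Path measures turn the existence of a ground state of a massless quantum field model into a question
on long-time correlations. For the spin-boson Hamiltonian
\begin{equation}\label{H}
H=-\eps\sigma_x\otimes 1+1\otimes\hf+\alpha\sigma_z\otimes\phi(\hat h),\qquad \eps>0,\quad\alpha\in\RR,
\end{equation}
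with dispersion relation $\omega$ and form factor $\hat h$, the path measure is a ferromagnetic Ising model
on the real line. Hirokawa, Hiroshima and L\H{o}rinczi \cite{HHL} used it to show that, if
$\hat h/\omega\in L^2$, then $H$ has a unique ground state for every $\alpha$, with super-exponentially decaying
boson number. In the present paper we assume only $\hat h,\hat h/\sqrt\omega\in L^2$ and find all $\alpha$ for
which a ground state exists.

For $\hat h/\omega\notin L^2$, ground states at small coupling were constructed in \cite{HH,BBKM}. Hasler,
Hinrichs and Siebert \cite{HHS} derived existence from a bound on the Ising susceptibility. The closest
earlier work is that of Betz, Hinrichs, Kraft and Polzer \cite{BHKP}; see \cite{HP} for extensions to generalized
spin-boson models. They proved that a single threshold separates existence from absence, that long range
order on the half-line implies absence in the infrared singular case, and that the threshold is finite if the Ising
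interaction is at least $C/(1+t^2)$. They left open whether these criteria are sharp and whether there is a ground
state at the threshold. In the Ohmic case Spohn \cite{Spo} had studied zero temperature limits of KMS states and
shown that their expected boson number diverges at a critical coupling. This does not by itself exclude an
eigenvector of $H$. Indeed, finiteness of the expected boson number in every ground state is a conjecture
discussed in \cite[Section 4.6]{HHL}.

Let $J$ be the interaction and $G$ the two-point function of the Ising model (see below), and put
\begin{equation}\label{quantities}
\chi=\int_\RR G(t)dt,\qquad M=\lim_{t\to\infty}G(t),\qquad \NN=\int_0^\infty tJ(t)G(t)dt .
\end{equation}
The critical coupling is $\ac=\sup\{\alpha\ge0\,|\,\chi<\infty\}$. Our results can be stated as follows.
\begin{enumerate}
\item[(1)] $H$ has a ground state if and only if $\NN<\infty$. In that case $\NN$ is the expected boson number,
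and the boson number decays super-exponentially (Theorem \ref{number}).
\item[(2)] $\ac>0$, and $H$ has a ground state for $|\alpha|<\ac$. For $|\alpha|>\ac$ we have $M>0$ and there is no
ground state (Theorem \ref{sharp}).
\item[(3)] $\ac=\infty$, i.e., $H$ has a ground state for every $\alpha$, if and only if
\begin{equation}\label{A}\tag{A}
\liminf_{p\downarrow0}\frac1{\log(1/p)}\int_{\RR^d}\frac{|\hat h(k)|^2}{\omega(k)(\omega(k)+p)}dk=0
\end{equation}
(Theorem \ref{finite}). This is the optimal replacement for $\hat h/\omega\in L^2$.
\item[(4)] If $\ac<\infty$, then $H$ has a ground state at $|\alpha|=\ac$ if and only if
\begin{equation}\label{B}\tag{B}
\sum_{j=0}^\infty\Bigl(1-\frac{\Lambda_{j+1}}{\Lambda_j}\Bigr)^2<\infty,\qquad\text{where }
\Lambda_j=\int_{\{\omega\le 2^{-j}\}}\frac{|\hat h(k)|^2}{\omega(k)}dk
\end{equation}
(Theorem \ref{critical}). Both alternatives occur (Corollary \ref{examples}).
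\end{enumerate}

Two of the ingredients concerning the Ising model have known lattice counterparts. Sharpness of the phase
transition is due to Aizenman, Barsky and Fern\'andez \cite{ABF}, and we use the finite-size quantity from the
proof of Duminil-Copin and Tassion \cite{DT}. Wang, Li, Chen and Yao \cite{WLCY} recently showed that an Ising
chain orders at low temperature if and only if the energy of a reversed interval grows at least logarithmically.
This extends \cite{FS}, with necessity due to Berbee \cite{Ber}, and the failure of \eqref{A} is the continuum
form of their condition. For the value of the critical magnetization in the Ohmic case see \cite{Bha}.

We do not use these results. Instead we derive long range order from a closed differential inequality for the
Laplace transform of $G$. It was suggested by the surface tension inequality of Bricmont, Lebowitz and Pfister
\cite{BLP}. We combine it with an infrared bound of the type found in \cite{FILS,SD}.

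The rest of Section 1 sets up the path measure. Section 2 relates the ground state to the boson number.
Section 3 contains three estimates on the two-point function. In Section 4 we combine them to prove (2)--(4).

\subsection{Definition}

Let $\omega:\RR^d\to[0,\infty)$ be measurable, even and positive almost everywhere. Let $h\in L^2(\RR^d)$ be
real-valued with $\hat h/\sqrt\omega\in L^2(\RR^d)$. On the boson Fock space $\mathcal F$ over $L^2(\RR^d)$, with
vacuum $\Omega$, put $\hf=d\Gamma(\omega)$, $N=d\Gamma(1)$ and $\phi(f)=(a^*(f)+a(f))/\sqrt2$, where $a(f)$ is
antilinear in $f$. Then \eqref{H} is self-adjoint on $D(\hf)\subset\mathbb C^2\otimes\mathcal F$ and bounded
below. A ground state is a normalized eigenvector for $E=\inf{\rm Spec}(H)$.

Put $v=\alpha\hat h/\sqrt2$ and let $\mu$ be the image of $|v(k)|^2dk$ under $\omega$. Thus $\mu$ is a finite
measure on $(0,\infty)$ with $\int y^{-1}\mu(dy)<\infty$. We call measures obtained in this way
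\emph{admissible}. This class is closed under sums and under multiplication by bounded non-negative Borel
functions. When several measures occur, we indicate the measure by a subscript. Define
\[
J(t)=\int e^{-|t|y}\mu(dy),\qquad \bar J(r)=\int_r^\infty J(t)dt,
\]
and, for $p>0$,
\begin{equation}\label{bst}
b(p)=\int\frac{\mu(dy)}{y(y+p)},\qquad s(p)=\int\frac{\mu(dy)}{(y+p)^2},\qquad
\tau(p)=\int\frac{p\,\mu(dy)}{y(y+p)^2}.
\end{equation}
Then $b=s+\tau$, $\tau=-pb'$ and $b(0+)=\int_0^\infty tJ(t)dt$. Since $b$ decreases and $pb(p)$ increases, the
function $\tilde b=2+4b$ satisfies
\begin{equation}\label{dom}
(y+p)\tilde b(p)\ge y\tilde b(y),\qquad y,p>0 .
\end{equation}

Let $\one=2^{-1/2}\binom11\otimes\Omega$ and $\Phi_T=e^{-TH}\one/\|e^{-TH}\one\|$. The semigroup $e^{-tH}$ is
positivity improving in the Schr\"odinger representation, which has the following known consequences; see
\cite[Section 2]{HHL} and, for general $\omega$, \cite[Sections 2.3 and 3]{BHKP}.

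\begin{proposition}\label{PF}
Let $\rho=(\one,1_{\{E\}}(H)\one)$. Then $\rho=\lim_{T\to\infty}(\one,\Phi_T)^2$, and $H$ has a ground state if
and only if $\rho>0$. In that case it is unique up to a phase and is given by $\gr=\lim_{T\to\infty}\Phi_T$.
\end{proposition}

\subsection{Path integral representation}

Let $(X_t)_{t\in\RR}$ be the stationary Markov process on $\{-1,1\}$ which jumps at rate $\eps$. For a compact
interval $I$ and a bounded symmetric kernel $V\ge0$, continuous off finitely many lines, set
\[
\av{F}_I^V=\frac{\EE[Fe^{W}]}{\EE[e^{W}]},\qquad W=\frac12\iint_{I^2}V(t,u)X_tX_u\,dt\,du,\qquad
G_I^V(t,u)=\av{X_tX_u}_I^V .
\]
For $I=[-T,T]$ and $V(t,u)=J(t-u)$ we write $\av{\cdot}_T$ and $G_T$. Let $\ev(f)=e^{a^*(f)}\Omega$, so that
$(\ev(f),\ev(f'))=e^{(f,f')}$ and $a(k)\ev(f)=f(k)\ev(f)$. We use the Feynman-Kac formula of \cite{HHL} in the
following form, where $\sigma=\pm1$ labels the eigenspaces of $\sigma_z$.

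\begin{lemma}\label{FK}
Let $f_\pm=-v\int_0^Te^{-t\omega}X_{\pm t}\,dt$. Then
\begin{equation}\label{fk1}
(e^{-TH}\one)(\sigma)=\frac{e^{\eps T}}{\sqrt2}\,
\EE\Bigl[e^{\frac12\iint_{[0,T]^2}J(t-u)X_tX_u\,dt\,du}\,\ev(f_+)\Bigm|X_0=\sigma\Bigr],
\end{equation}
and for $0\le t\le T$
\begin{equation}\label{fk2}
G_T(0,t)=\frac{(\one,e^{-TH}\sigma_ze^{-tH}\sigma_ze^{-(T-t)H}\one)}{(\one,e^{-2TH}\one)}.
\end{equation}
\end{lemma}
\begin{proof}
For a step function $x$ with values $\pm1$ put $f_t=-v\int_0^te^{-(t-u)\omega}x_u\,du\in D(\omega)$ and
\[
\Psi_t=\exp\Bigl(\frac12\iint_{[0,t]^2}J(u-w)x_ux_w\,du\,dw\Bigr)\ev(f_t).
\]
Since $\hf\ev(f)=a^*(\omega f)\ev(f)$, we have $\partial_t\Psi_t=-(\hf+x_t(a^*(v)+a(v)))\Psi_t$ and
$\Psi_0=\Omega$. Expand $e^{-TH}$ in the Dyson series in the bounded operator $\eps\sigma_x$. The $n$th term of
$(e^{-TH}\one)(\sigma)$ is $2^{-1/2}\eps^n$ times the integral of $\Psi_T$ over the paths with $n$ jumps and
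$x_T=\sigma$. With $X_t=x_{T-t}$ this is \eqref{fk1}. A factor $\sigma_z$ inserted at time $u$ multiplies the
integrand by $x_u$, which gives \eqref{fk2}.
\end{proof}

\subsection{Correlation inequalities}

For $t_1,\dots,t_4\in I$ abbreviate $\av{12}=\av{X_{t_1}X_{t_2}}_I^V$, and so on.

\begin{lemma}\label{ineq}
\begin{itemize}
\item[(1)] $G_I^V$ is non-negative and non-decreasing in $V$ and in $I$, and $\av{1234}\ge\av{12}\av{34}$.
\item[(2)] $\av{1234}-\av{12}\av{34}\ge\av{13}\av{24}-\av{14}\av{23}$.
\item[(3)] $\av{1234}-\av{12}\av{34}\le\av{13}\av{24}+\av{14}\av{23}$.
\item[(4)] If $I'\subset I$ is a compact interval, $t\in I'$ and $t'\in I\setminus I'$, then
\[
G_I^V(t,t')\le\sum_{e\in\partial I'\setminus\partial I}G_{I'}^V(t,e)G_I^V(e,t')
+\int_{I'}du\int_{I\setminus I'}dw\,G_{I'}^V(t,u)V(u,w)G_I^V(w,t').
\]
\end{itemize}
\end{lemma}
\begin{proof}
Replace $W$ by its Riemann sum on $I\cap\delta\mathbb Z$. The spins at these points then form a finite Ising
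ferromagnet with couplings $K_{uw}=\delta^2V(u,w)$, plus ${\rm artanh}(e^{-2\eps\delta})$ for nearest neighbours.
Almost every path is a step function, so correlations converge as $\delta\downarrow0$ by dominated convergence.
It therefore suffices to consider finite ferromagnets, as in \cite{SD,BHKP}.

There (1) consists of the Griffiths inequalities and (3) is the Lebowitz inequality \cite{Leb}. Inequality (2) is
Ginibre's \cite{Gin}. To see it, take independent copies $\sigma,\sigma'$ and put $\eta=\sigma\sigma'$. Given
$\eta$, the law of $\sigma$ is ferromagnetic. Hence
$\sigma_1\sigma_2\sigma_3\sigma_4(1-\eta_3\eta_4)(1-\eta_2\eta_4)$ has non-negative mean, which is (2).

Finally, the Simon-Lieb inequality \cite{Sim,Lie}, in the form of \cite[Lemma 2.7]{DT}, states that for $t\in S$
and $t'\notin S$
\[
\av{\sigma_t\sigma_{t'}}\le\sum_{u\in S,\,w\notin S}\tanh(K_{uw})\av{\sigma_t\sigma_u}_S\av{\sigma_w\sigma_{t'}},
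\]
where $\av{\cdot}_S$ retains only the bonds inside $S$. Take $S=I'\cap\delta\mathbb Z$. Bounding $\tanh K_{uw}$ by
$1$ for nearest neighbours and by $K_{uw}$ otherwise, we obtain (4).
\end{proof}

By (1), $G_T(t,u)$ increases as $T\to\infty$ to a limit $G(t-u)$. The function $G$ is even, is non-decreasing in
$\mu$, and satisfies $e^{-2\eps|t|}\le G(t)\le1$. Interchanging increasing limits, we see that
\begin{equation}\label{left}
G_{\mu_n}\uparrow G_\mu\quad\text{whenever } J_{\mu_n}\uparrow J_\mu .
\end{equation}
We put $A(p)=\int_0^\infty e^{-pt}G(t)dt$ and $g(p)=pA(p)\le 1$.

\section{Ground state and boson number}
\subsection{Fluctuations of the boson number}

For a Borel set $B\subset(0,\infty)$ let $N_B=d\Gamma(1_B(\omega))$, $J_B(t)=\int_Be^{-|t|y}\mu(dy)$ and
\[
Y_B=(f_-,1_B(\omega)f_+)=\int_{-T}^0dt\int_0^Tdu\,J_B(t-u)X_tX_u .
\]
We omit the subscript when $B=(0,\infty)$. By \eqref{fk1} and the Markov property at time $0$,
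\begin{equation}\label{gen}
(\Phi_T,e^{\beta N_B}\Phi_T)=\av{e^{(e^\beta-1)Y_B}}_T,\qquad\beta\in\RR .
\end{equation}

\begin{lemma}\label{squeeze}
Let $n_0=\av{Y_B}_T$. For every $\beta\in\RR$ with $(e^{2\beta}-1)n_0<1$,
\[
(\Phi_T,e^{\beta N_B}\Phi_T)\le\bigl(1-(e^{2\beta}-1)n_0\bigr)^{-1/2}.
\]
\end{lemma}
\begin{proof}
Let $n(\beta)$ be the logarithmic derivative of \eqref{gen}, so that $n(0)=n_0$. Then $n$ and $n'$ are the mean
and the variance of $N_B$ in the state $\Psi=e^{\beta N_B/2}\Phi_T/\|e^{\beta N_B/2}\Phi_T\|$. Let $\av\cdot'$
be the expectation obtained from $\av\cdot_T$ by adding $(e^\beta-1)J_B$ to the kernel on pairs of times of
opposite sign. The new kernel is non-negative. With $F_\pm=e^{\beta/2}f_\pm$, formula \eqref{fk1} gives
\[
\Bigl(\prod_ia(k_i)\Psi,\prod_ja(l_j)\Psi\Bigr)=\Bigl\langle\prod_i\overline{F_-(k_i)}\prod_jF_+(l_j)\Bigr\rangle'
\]
for almost all $k_i,l_j\in\omega^{-1}(B)$. All momentum integrals below are over this set.

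Put $\gamma(k,l)=(a(k)\Psi,a(l)\Psi)$ and $\kappa(k,l)=(\Psi,a(k)a(l)\Psi)$. The quantity
$\|a(k)a(l)\Psi\|^2$ is the integral of a four-point function against a non-negative weight. By Lemma
\ref{ineq}(3) and time reflection symmetry,
\[
\|a(k)a(l)\Psi\|^2\le\gamma(k,k)\gamma(l,l)+|\gamma(k,l)|^2+|\kappa(k,l)|^2 .
\]
We have $\int\gamma(k,k)dk=n$ and $|\gamma(k,l)|^2\le\gamma(k,k)\gamma(l,l)$. Moreover,
$\|a^*(f)\Psi\|^2\le1+n$ for unit vectors $f$ supported in $\omega^{-1}(B)$. Hence
$\int|\kappa(k,l)|^2dk\le(1+n)\|a(l)\Psi\|^2$, and
\begin{equation}\label{kappa}
\iint|\kappa(k,l)|^2dk\,dl\le n(1+n).
\end{equation}
Thus $(\Psi,N_B(N_B-1)\Psi)\le3n^2+n$, that is, $n'\le2n(1+n)$.

It follows that $e^{-2\beta}n/(1+n)$ is non-increasing in $\beta$. With $u_0=n_0/(1+n_0)$, we therefore have
$n(\beta)\le u_0e^{2\beta}/(1-u_0e^{2\beta})$ for $\beta\ge0$ in the stated range, and the reverse inequality for
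$\beta\le0$. In both cases $\int_0^\beta n\le\frac12\log\frac{1-u_0}{1-u_0e^{2\beta}}$, which is the claim.
\end{proof}

\subsection{Existence of the ground state}

\begin{theorem}\label{number}
We have
\begin{equation}\label{overlap}
e^{-\NN}\le\rho\le(1+\NN)^{-1/2}.
\end{equation}
In particular, $H$ has a ground state if and only if $\NN<\infty$. In that case $\gr\in D(e^{\beta N})$ for all
$\beta>0$, and $(\gr,N\gr)=\NN$.
\end{theorem}
\begin{proof}
The vacuum component of \eqref{fk1} does not depend on $\sigma$. Therefore
\[
(\one,\Phi_T)^2=\lim_{\beta\to-\infty}(\Phi_T,e^{\beta N}\Phi_T)=\av{e^{-Y}}_T .
\]
This is at least $e^{-\av Y_T}$ by Jensen's inequality, and at most $(1+\av Y_T)^{-1/2}$ by Lemma
\ref{squeeze}. Since $\av Y_T\uparrow\NN$, Proposition \ref{PF} gives \eqref{overlap}.

Let $\NN<\infty$ and $\beta>0$. For $B=(0,\delta]$ we have $\av{Y_B}_T\le\int_0^\infty tJ_B(t)G(t)dt$, which tends
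to $0$ as $\delta\downarrow0$. By Lemma \ref{squeeze} we can fix $\delta$ so that
$(\Phi_T,e^{2\beta N_B}\Phi_T)\le2$ for all $T$. Since $|Y_{B^c}|\le\int_{B^c}y^{-2}\mu(dy)<\infty$,
\eqref{gen} shows that $(\Phi_T,e^{2\beta N_{B^c}}\Phi_T)$ is bounded in $T$ as well. By the Schwarz inequality,
$\sup_T(\Phi_T,e^{\beta N}\Phi_T)<\infty$. As $\Phi_T\to\gr$ and $\beta$ is arbitrary, the remaining claims follow
from Fatou's lemma and uniform integrability.
\end{proof}

The lower bound in \eqref{overlap} is a variant of the arguments in \cite{HHL,BHKP}; the new part is the upper
bound. At the critical coupling we will use the following reformulation.

\begin{corollary}\label{Q}
$H$ has a ground state if and only if $Q=\int A(y)^2s(y)\mu(dy)<\infty$.
\end{corollary}
\begin{proof}
We may assume $\mu\ne0$. Note that
\[
\int_0^\infty\!\!\int_0^\infty e^{-yt-y't'}G(t-t')\,dt\,dt'=\frac{A(y)+A(y')}{y+y'} .
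\]
Let $P$ be the integral of the square of this expression with respect to $\mu\otimes\mu$. Then $2Q\le P\le4Q$.
Take $\beta=0$ and $B=(0,\infty)$ in \eqref{kappa} and let $T\to\infty$. Monotone convergence gives
$P\le\NN(1+\NN)$.

Conversely, Lemma \ref{ineq}(4) with $I'=[-T,0]$ shows that for $t<0<t'$
\[
G(t'-t)\le G(t)G(t')+\int_{-\infty}^0du\int_0^\infty dw\,G(t-u)J(w-u)G(t'-w).
\]
Multiplying by $J(t'-t)$ and integrating, we get $\NN\le\int A^2d\mu+P$. Splitting the integral at $y=1$ gives
$\int A^2d\mu\le Q/s(1)+\mu((1,\infty))$. Thus $\NN<\infty$ if and only if $Q<\infty$.
\end{proof}

\section{Two-point function of the path measure}
\subsection{Infrared bound}

\begin{proposition}\label{IR}
There is a probability measure $\nu$ on $[0,\infty)$ with $G(t)=\int e^{-|t|x}\nu(dx)$. If $\mu\ne0$, then
\begin{equation}\label{ir}
g'(p)\le\frac1{4p\tau(p)},\qquad p>0 .
\end{equation}
\end{proposition}
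\begin{proof}
Suppose first that $\mu$ has compact support in $(0,\infty)$. Then $\NN\le b(0+)<\infty$, so $\gr$ exists. Put
$K=H-E$. Letting $T\to\infty$ in \eqref{fk2}, we obtain $G(t)=(\sigma_z\gr,e^{-|t|K}\sigma_z\gr)$. We take for
$\nu$ the spectral measure of $K$ in the vector $\sigma_z\gr$.

For a real continuous function $F$ on $(0,\infty)$ let
\[
S_F=a^*(F(\omega)v)+a(F(\omega)v),\qquad D_F=a^*(F(\omega)v)-a(F(\omega)v),\qquad \mu(F)=\int Fd\mu .
\]
Write $yF$ for the function $y\mapsto yF(y)$. As forms on $D(\hf)$,
\[
[H,S_F]=D_{yF},\qquad[H,D_F]=S_{yF}+2\mu(F)\sigma_z,\qquad[S_F,D_{\tilde F}]=2\mu(F\tilde F).
\]
Hence $\xi=D_F\gr$ and $\zeta=S_{yF}\gr$ belong to $D(H)$, and
\[
K\xi-\zeta=2\mu(F)\sigma_z\gr,\qquad K\zeta=D_{y^2F}\gr .
\]
Since $S_F$ is symmetric while $D_F$ and $\sigma_zD_F$ are antisymmetric, taking real parts gives
$(\xi,K\xi)=\mu(yF^2)$ and $(\zeta,K\zeta)=\mu(y^3F^2)$. In a spectral representation of $K$ we have
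$|x\xi-\zeta|^2\le(x^2+p^2)(|\xi|^2+p^{-2}|\zeta|^2)$. Multiplying by $x/(x^2+p^2)$ and integrating, we find
\[
4\mu(F)^2\int\frac{x\,\nu(dx)}{x^2+p^2}\le\mu(yF^2)+p^{-2}\mu(y^3F^2).
\]
For $F(y)=p^2/(y(y^2+p^2))$ the right hand side equals $\mu(F)$, and $\mu(F)\ge p\tau(p)$. Thus
\begin{equation}\label{ir2}
\int\frac{x\,\nu(dx)}{x^2+p^2}\le\frac1{4p\tau(p)} .
\end{equation}

For general $\mu$ apply this to $1_{[1/n,n]}\mu$. By \eqref{left} and the continuity theorem for Laplace
transforms, the measures $\nu_n$ converge weakly to a probability measure $\nu$ which represents $G$. Inequality
\eqref{ir2} passes to the limit. Since $g'(p)=\int x(x+p)^{-2}\nu(dx)$, \eqref{ir} follows.
\end{proof}

In particular, $G$ is non-increasing on $[0,\infty)$, and $g(p)=\int\frac p{x+p}\nu(dx)$ is non-decreasing with
$g(0):=g(0+)=\nu(\{0\})=M$. For a given $\mu\ne0$ and $q>0$ define
\[
q^*=\sup\{p\in(0,q]\,|\,s(p)\ge b(p)/2\},
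\]
with $q^*=0$ if this set is empty. If $q^*>0$, then by continuity
\begin{equation}\label{balanced}
s(q^*)\ge b(q^*)/2\ge b(q)/2,\qquad\tau(q^*)\le s(q^*).
\end{equation}

\begin{corollary}\label{gap}
For every admissible $\mu'\ge\mu/2$ we have $g_{\mu'}(q^*)\ge g_{\mu'}(q)-2/b(q)$.
\end{corollary}
\begin{proof}
On $(q^*,q]$ we have $\tau>b/2$. By \eqref{ir}, $g_{\mu'}'\le1/(2p\tau)\le2\tau/(pb^2)=(2/b)'$ there. Now integrate.
\end{proof}

\subsection{Lower bound for infinite susceptibility}

\begin{proposition}\label{lower}
We have $\ac>0$, and $\chi<\infty$ if and only if $|\alpha|<\ac$. If $\chi=\infty$, then $g(p)\ge1/\tilde b(p)$ for
all $p>0$.
\end{proposition}
\begin{proof}
Following \cite{DT}, define
\[
\varphi(L)=2G_L(0,L)+\int_{-L}^LG_L(0,u)\bigl(\bar J(L-u)+\bar J(L+u)\bigr)du ,
\]
and let $\chi_T=\sup_t\int_{-T}^TG_T(t,t')dt'$. Lemma \ref{ineq}(4) with $I'=[t-L,t+L]\cap[-T,T]$, together with
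Lemma \ref{ineq}(1), gives $\chi_T\le2L+\varphi(L)\chi_T$. So $\chi<\infty$ if $\varphi(L)<1$ for some $L$. On the
other hand,
\begin{equation}\label{phi}
\varphi(L)\le2G(L)+4\int_0^LG(u)\bar J(L-u)du ,
\end{equation}
which tends to $0$ as $L\to\infty$ if $\chi<\infty$. Since $\varphi(L)$ is continuous in $\alpha$, the set
$\{\alpha\,|\,\chi<\infty\}$ is open. It contains $0$, and $\chi$ is non-decreasing in $|\alpha|$. This proves the
first statement.

If $\chi=\infty$, then $\varphi(L)\ge1$ for all $L$. Integrate \eqref{phi} against $pe^{-pL}dL$ and use
$\int_0^\infty e^{-pr}\bar J(r)dr=b(p)$. The result is $1\le(2+4b(p))g(p)$.
\end{proof}

\subsection{A differential inequality}

\begin{proposition}\label{diff}
Let $\mu,\lambda$ be admissible, and let $g_\theta,\nu_\theta$ correspond to $\mu+\theta\lambda$, $\theta\ge0$. For
every $p>0$ and almost every $\theta$,
\begin{equation}\label{di}
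\partial_\theta\log g_\theta(p)\ge\Gamma_\theta(p):=\iint\frac{x\,\nu_\theta(dx)\lambda(dy)}{(x+p)(y+p)(x+y+p)} .
\end{equation}
Moreover, for all $q\ge p$,
\begin{equation}\label{di2}
\Gamma_\theta(p)\ge s_\lambda(q)\bigl(g_\theta(q)-g_\theta(p)\bigr).
\end{equation}
\end{proposition}
\begin{proof}
For $0<t<T$,
\[
\partial_\theta G_T(0,t)=\iint_{-T<u<w<T}J_\lambda(w-u)
\bigl(\av{X_0X_tX_uX_w}_T-G_T(0,t)G_T(u,w)\bigr)du\,dw .
\]
The integrand is non-negative. We keep only the region $0<u<w<t$ and apply Lemma \ref{ineq}(2) there.
Integrating in $\theta$ and letting $T\to\infty$, we obtain
\[
G_{\theta_2}(t)-G_{\theta_1}(t)\ge\int_{\theta_1}^{\theta_2}d\theta\iint_{0<u<w<t}J_\lambda(w-u)
\bigl(G_\theta(u)G_\theta(t-w)-G_\theta(w)G_\theta(t-u)\bigr)du\,dw .
\]
Put $A_{\theta,r}=\int_0^\infty e^{-pu}G_\theta(u+r)du=\int\frac{e^{-xr}}{x+p}\nu_\theta(dx)$. With $r=w-u$, the
Laplace transform in $t$ of the inner double integral is
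\[
\int_0^\infty J_\lambda(r)e^{-pr}(A_{\theta,0}^2-A_{\theta,r}^2)dr\ge
A_{\theta,0}\int_0^\infty J_\lambda(r)e^{-pr}(A_{\theta,0}-A_{\theta,r})dr=A_\theta(p)\Gamma_\theta(p).
\]
The monotone function $\theta\mapsto A_\theta(p)$ is differentiable almost everywhere, and \eqref{di} follows.
Inequality \eqref{di2} follows from
\[
\frac1{(y+p)(x+y+p)}\ge\frac1{(y+q)^2}\,\frac q{x+q},\qquad
\frac x{x+p}\,\frac q{x+q}\ge\frac q{x+q}-\frac p{x+p}.\qedhere
\]
\end{proof}

We may integrate \eqref{di}, since the increment of a non-decreasing function is at least the integral of its
derivative.

\begin{corollary}\label{logistic}
If $0<m\le g_\mu(q)$ and $0<p\le q$, then $g_{\mu+\lambda}(p)\ge m-(q/p)e^{-ms_\lambda(q)}$.
\end{corollary}
\begin{proof}
Let $z(\theta)=g_\theta(p)$. We may assume $z(1)<m$. Since $A$ is decreasing, $z(0)\ge mp/q$. By Proposition
\ref{diff}, $z'\ge s_\lambda(q)z(m-z)$ almost everywhere on $[0,1]$. So $\log(z/(m-z))$ increases by at least
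$ms_\lambda(q)$ on this interval, starting from a value at least $\log(p/q)$. The claim follows since $z\le1$.
\end{proof}

\section{Phase transition}
\subsection{Finiteness of the critical coupling}

\begin{theorem}\label{finite}
$\ac=\infty$ if and only if \eqref{A} holds.
\end{theorem}

Condition \eqref{A} says that $\liminf_{p\downarrow0}b(p)/\log(1/p)=0$. If it fails, then the hypothesis of Lemma
\ref{order} below holds for large $\alpha$, since $b$ is positive, decreasing and proportional to $\alpha^2$. The
theorem therefore follows from the next two lemmas. The first uses the classical idea of looking for points
which no long bond passes over, cf.\ \cite{AN}.

\begin{lemma}\label{disorder}
If $\liminf_{p\downarrow0}b(p)/\log(1/p)=0$, then $\chi<\infty$.
\end{lemma}
\begin{proof}
Let $U(r)=\int_0^r\bar J=\int y^{-2}(1-e^{-ry})\mu(dy)\le2b(1/r)$ and $\eta=1/64$. The function
$U(r)-\eta\log r$ tends to $+\infty$ as $r\downarrow0$ and is not bounded below. Hence there are arbitrarily large
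$\ell$ at which it is negative and attains its minimum over $(0,\ell]$. Fix such an $\ell$ with
$\eps\ell^{1-2\eta}\ge1$. Then
\begin{equation}\label{record}
U(\ell)\le\eta\log\ell,\qquad U(\ell)-U(r)\le\eta\log(\ell/r)\quad(0<r\le\ell),\qquad\ell\bar J(\ell)\le\eta .
\end{equation}
Write $J=J_1+J_2$ with $J_1=1_{[-\ell,\ell]}J$. Let $C_\theta$ be the two-point function on $[-T,T]$ for the kernel
$J_1+\theta J_2$, and $\chi_\theta=\sup_t\int_{-T}^T C_\theta(t,t')dt'$.

We bound $\chi_0$ by the random cluster representation. Take independent Poisson processes of \emph{cuts} on
$\RR$, with intensity $\eps$, and of \emph{bridges} $(u,w)$, $u<w$, with intensity $2J_1(w-u)du\,dw$. Cut $[-T,T]$
at the cuts, join the pieces by the bridges lying in $[-T,T]$, and let $k$ be the number of components. Given the
cuts and a sign on each piece, the probability that no bridge joins opposite signs is a constant multiple of
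$e^W$, where $W$ is formed with the kernel $J_1$. Summing over the signs gives
$C_0(t,t')=\EE[2^k1_{\{t\leftrightarrow t'\}}]/\EE[2^k]$. Adding a bridge or removing a cut does not increase $k$
and preserves connections. By the Harris inequality for Poisson processes \cite[Theorem 20.4]{LP},
$C_0(t,t')\le\PP(t\leftrightarrow t')$.

Call a cut \emph{free} if no bridge passes over it. The mean number of bridges passing over two given points at
distance $r\le\ell$ is $2c(r)$, where $c(r)=\int_r^\ell(u-r)J(u)du\le U(\ell)-U(r)$. Let $Z$ be the number of free
cuts in an interval of length $\ell$. By \eqref{record},
\[
\EE Z=\eps\ell e^{-2c(0)}\ge1,\qquad
\EE Z^2\le\EE Z+(\EE Z)^2\iint_{[0,1]^2}|u-w|^{-2\eta}du\,dw\le3(\EE Z)^2 .
\]
Thus $\PP(Z>0)\ge1/3$. These events are independent for intervals at mutual distance at least $\ell$, and a free
cut between $t$ and $t'$ disconnects them. Hence $C_0(t,t')\le(2/3)^{\lfloor|t-t'|/2\ell\rfloor}$ and
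$\chi_0\le12\ell$.

By Lemma \ref{ineq}(3), $\partial_\theta C_\theta(t,t')\le\iint C_\theta(t,u)J_2(u-w)C_\theta(w,t')du\,dw$. Also
$\|J_2\|_1=2\bar J(\ell)\le1/(32\ell)$. So $\chi_\theta\le12\ell+(32\ell)^{-1}\int_0^\theta\chi_{\theta'}^2d\theta'$.
Comparison with the corresponding differential equation gives $\chi_1\le20\ell$, uniformly in $T$.
\end{proof}

\begin{lemma}\label{order}
Let $p_0=6\eps$ and $\beta=2304$. If $b(p)\ge\beta(1+\log(p_0/p))$ for $0<p\le p_0$, then $M\ge1/2$.
\end{lemma}
\begin{proof}
We use one half of $\mu$ for the infrared bound and add the other half scale by scale. Put $\mu_0=\mu/2$,
$q_{-1}=\infty$, $s_{-1}=0$ and $q_n=p_n^*$. As long as $q_n>0$, define
\[
s_n=s(q_n),\qquad p_{n+1}=q_ne^{-s_n/32},\qquad\lambda_n=\tfrac12 1_{(q_n/2,\,q_{n-1}/2]}\,\mu,\qquad
\mu_{n+1}=\mu_n+\lambda_n .
\]
Then $\mu/2\le\mu_n\le\mu$. By \eqref{balanced} we have $s_n\ge b(p_n)/2$, and by assumption
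$b(p_{n+1})\ge\beta s_n/32=72s_n$. Consequently $b(p_n)\ge36^n\beta$ and $s_n\ge36s_{n-1}$. From \eqref{bst} and
\eqref{balanced},
\[
\int_{y\le q_n/2}\frac{\mu(dy)}{(y+q_n)^2}\le\frac{\tau(q_n)}2\le\frac{s_n}2,\qquad
\int_{y>q_{n-1}/2}\frac{\mu(dy)}{(y+q_n)^2}\le9s_{n-1}\le\frac{s_n}4 .
\]
Therefore $s_{\lambda_n}(q_n)\ge s_n/8$.

Let $m_n=\frac34-66\sum_{j<n}b(p_j)^{-1}$, and note that $m_n-2/b(p_n)\ge\frac34-68/\beta>\frac12$. We claim
that $g_{\mu_n}(p_n)\ge m_n$. For $n=0$ this follows from $G(t)\ge e^{-2\eps|t|}$. If it holds for $n$, then
Corollary \ref{gap} gives
\[
g_{\mu_n}(q_n)\ge m:=m_n-2/b(p_n)>1/2 .
\]
If $q_n=0$, this already shows $M\ge1/2$. Otherwise, Corollary \ref{logistic} gives
\[
g_{\mu_{n+1}}(p_{n+1})\ge m-e^{s_n/32}e^{-s_n/16}\ge m-\frac{32}{s_n}\ge m-\frac{64}{b(p_n)}=m_{n+1}.
\]
So if the construction does not stop, then $g_\mu(p_n)\ge1/2$ for all $n$. Since $b(p_n)\to\infty$, we have
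$p_n\to0$, and again $M\ge1/2$.
\end{proof}

\subsection{Away from the critical coupling}

If $\ac<\infty$, then \eqref{A} fails, so $b(0+)=\infty$ for every $\alpha\ne0$.

\begin{theorem}\label{sharp}
If $|\alpha|<\ac$, then $H$ has a ground state. If $|\alpha|>\ac$, then $M>0$ and $H$ has no ground state.
\end{theorem}
\begin{proof}
If $\chi<\infty$, then $tG(t)\le\chi$ by monotonicity. So $\NN\le\chi\bar J(0)<\infty$, and Theorem
\ref{number} applies. If $|\alpha|>\ac$ and $M>0$, then $\NN\ge Mb(0+)=\infty$. It remains to prove that $M>0$
above $\ac$.

Let $\mu$ and $b$ correspond to $\ac$, and apply Proposition \ref{diff} with $\lambda=\mu$. Suppose, for a
contradiction, that $g_{2\vartheta}(0)=0$ for some $\vartheta>0$.

\emph{Step 1. We show that $g_\vartheta(p)b(p)\to\infty$ as $p\downarrow0$.} For $0\le\theta\le\vartheta$ we have
$\nu_\theta(\{0\})=0$. By monotone convergence and Proposition \ref{lower}, as $p\downarrow0$,
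\[
\Gamma_\theta(p)\uparrow\int\frac{g_\theta(y)}{y^2}\mu(dy)\ge\int\frac{\mu(dy)}{y^2\tilde b(y)} .
\]
The last integral is infinite. Otherwise \eqref{dom} and dominated convergence would give
\[
\frac{b(p)}{\tilde b(p)}=\int\frac{\mu(dy)}{y(y+p)\tilde b(p)}\to0\qquad(p\downarrow0),
\]
whereas the left hand side tends to $1/4$. Integrating \eqref{di} over $[0,\vartheta]$, we obtain
$g_\vartheta(p)/g_0(p)\to\infty$. Since $g_0\ge1/\tilde b$, the claim follows.

\emph{Step 2. We show that for $\theta\ge0$ and $p\le q$}
\begin{equation}\label{di3}
\Gamma_\theta(p)\ge\tfrac12b(q)\bigl(g_\theta(q)-g_\theta(p)\bigr)-1 .
\end{equation}
If $q^*<p$, the right hand side is non-positive by Corollary \ref{gap}. If $q^*\ge p$, apply \eqref{di2} with
$q^*$ in place of $q$, and then \eqref{balanced} and Corollary \ref{gap}.

\emph{Step 3. Iteration.} Let $R=\max(24,384/\vartheta)$. By Step 1 there is $q_0$ with $g_\vartheta b\ge R$ on
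$(0,q_0]$. Define $q_n\downarrow0$ by $b(q_n)=2^nb(q_0)$, and put $m=R/b(q_0)$. Then
$g_\vartheta(q_n)\ge2^{-n}m$. Set
\[
m_n=\frac m2\Bigl(1+\Bigl(\frac23\Bigr)^n\Bigr),\qquad\theta_0=\vartheta,\qquad
\theta_{n+1}=\theta_n+\frac{24}R(n+1)\Bigl(\frac34\Bigr)^n .
\]
Note that $\theta_n\le\vartheta+384/R\le2\vartheta$. We claim that $g_{\theta_n}(q_n)\ge m_n$. This holds for
$n=0$. Suppose that it holds for $n$ and fails for $n+1$. By monotonicity in $\theta$ and \eqref{di3}, for all
$\theta\in[\theta_n,\theta_{n+1}]$,
\[
\Gamma_\theta(q_{n+1})\ge\tfrac12b(q_n)(m_n-m_{n+1})-1=\frac R{12}\Bigl(\frac43\Bigr)^n-1
\ge\frac R{24}\Bigl(\frac43\Bigr)^n .
\]
Then \eqref{di} gives $g_{\theta_{n+1}}(q_{n+1})\ge e^{n+1}2^{-n-1}m>m_{n+1}$, contrary to our supposition. This
proves the claim. Hence $g_{2\vartheta}(q_n)\ge m/2$ for all $n$, which contradicts $g_{2\vartheta}(0)=0$.
\end{proof}

\subsection{At the critical coupling}

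\begin{theorem}\label{critical}
Let $\ac<\infty$ and $|\alpha|=\ac$. Then $H$ has a ground state if and only if \eqref{B} holds.
\end{theorem}
\begin{proof}
Let $\Lambda(p)=\int_{y\le p}y^{-1}\mu(dy)$, which is positive since $b(0+)=\infty$. Condition \eqref{B} involves
only ratios, so we may take $\Lambda_j=\Lambda(2^{-j})$. Put $r_j=1-\Lambda_{j+1}/\Lambda_j$ and
$I_j=(2^{-j-1},2^{-j}]$. Then
\begin{equation}\label{shell}
2^{-j-1}r_j\Lambda_j\le\mu(I_j)\le2^{-j}r_j\Lambda_j .
\end{equation}
Below, $C$ and $c$ denote positive constants whose values may change.

Suppose that $H$ has a ground state. By Corollary \ref{Q} and Proposition \ref{lower},
\begin{equation}\label{Q0}
\int\frac{s(y)}{y^2\tilde b(y)^2}\mu(dy)\le Q<\infty .
\end{equation}
For $y'\ge y$ we have $y'+p\ge(y+y')/2$. Writing $s(p)^2$ as a symmetric double integral, we get
\[
\frac{s(p)^2}{\tilde b(p)^2}\le8\int\frac{s(y)}{(y+p)^2\tilde b(p)^2}\mu(dy).
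\]
By \eqref{dom}, \eqref{Q0} and dominated convergence, the right hand side tends to $0$ as $p\downarrow0$. Thus
$s(p)/b(p)\to0$. Splitting the integral defining $b(p)$ at $y=p$ gives $pb(p)\le\Lambda(p)+2ps(p)$. Hence
$p\tilde b(p)\le C\Lambda(p)$ for small $p$. For $y\in I_j$ we also have $s(y)\ge4^{j-1}\mu(I_j)$. By
\eqref{shell}, the contribution of $I_j$ to \eqref{Q0} is therefore at least $cr_j^2$ for all large $j$. This proves
\eqref{B}.

Conversely, assume \eqref{B}. Then $r_j\to0$, and so
\begin{equation}\label{slow}
\Lambda_i\le C2^{(j-i)/4}\Lambda_j,\qquad0\le i\le j .
\end{equation}
For $1/2\le\theta<1$ the measure $\theta\mu$ has finite susceptibility, so $g_{\theta\mu}(0)=0$. Since
$\tau(q)\ge\Lambda(q)/(4q)$, \eqref{ir} gives $g_{\theta\mu}'(q)\le2/\Lambda(q)$. By \eqref{slow}, for $p\in I_j$,
\[
g_{\theta\mu}(p)\le2\sum_{i\ge j}\frac{2^{-i-1}}{\Lambda_{i+1}}\le\frac{C2^{-j}}{\Lambda_j}.
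\]
Letting $\theta\uparrow1$ and using \eqref{left}, we obtain $A(p)\le C/\Lambda_j$ on $I_j$.

Now consider $Q=\iint A(y)^2(y+y')^{-2}\mu(dy)\mu(dy')$. By \eqref{shell} and \eqref{slow}, the region
$y,y'\le1$ contributes at most
\[
C\sum_{i,j\ge0}2^{-|i-j|}r_ir_j\frac{\Lambda_i}{\Lambda_j}\le C\sum_{i,j\ge0}2^{-3|i-j|/4}r_ir_j
\le C\sum_{j\ge0}r_j^2<\infty .
\]
The region $y\le1<y'$ contributes at most $C\sum_j2^{-j}/\Lambda_j$, which is finite by \eqref{slow}. In the region
$y>1$ the integrand is at most $1$. Thus $Q<\infty$, and a ground state exists by Corollary \ref{Q}.
\end{proof}

\subsection{Classification and examples}

Theorems \ref{finite}, \ref{sharp} and \ref{critical} combine to give the following classification.

\begin{theorem}\label{main}
The set of $\alpha$ for which $H$ has a ground state is
\begin{itemize}
\item[(1)] $\RR$, if \eqref{A} holds;
\item[(2)] $[-\ac,\ac]$, if \eqref{A} fails and \eqref{B} holds;
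\item[(3)] $(-\ac,\ac)$, if both \eqref{A} and \eqref{B} fail.
\end{itemize}
In cases (2) and (3) we have $0<\ac<\infty$.
\end{theorem}

All three cases occur with $\hat h/\omega\notin L^2$. We write $\asymp$ for two-sided bounds with positive
constants near $k=0$.

\begin{corollary}\label{examples}
Let $d=3$ and $\omega(k)=|k|$.
\begin{itemize}
\item[(1)] If $|\hat h(k)|^2\asymp|k|^{-1}(\log1/|k|)^{-a}$ with $0<a\le1$, then $H$ has a ground state for every
$\alpha$.
\item[(2)] If $|\hat h(k)|^2\asymp|k|^{-2}(\log1/|k|)^{-1-a}$ with $a>0$, then $\ac<\infty$, and $H$ has a ground
state if and only if $|\alpha|\le\ac$.
\item[(3)] If $|\hat h(k)|^2\asymp|k|^{a-2}$ with $0<a\le1$ (the sub-Ohmic and Ohmic cases), then $\ac<\infty$,
and $H$ has a ground state if and only if $|\alpha|<\ac$. Moreover, $(\gr,N\gr)\to\infty$ and $\rho\to0$ as
$|\alpha|\uparrow\ac$.
\end{itemize}
\end{corollary}
\begin{proof}
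In (1) we have $b(p)=o(\log1/p)$. In (2), $\Lambda_j$ is of order $j^{-a}$ and $r_j$ is of order $1/j$. Hence
\eqref{B} holds, and \eqref{A} fails because $b(p)\ge\Lambda(p)/(2p)$. In (3), $b(p)\ge c\log(1/p)$ and $r_j$ is
bounded below. The last assertion follows from Theorem \ref{number}, since $\NN$ increases to its value at $\ac$
by \eqref{left}, and that value is infinite.
\end{proof}

These results also answer the questions raised in \cite[Section 4.6]{HHL}. Every ground state has finite expected
boson number. If an infrared cutoff is removed, then by \eqref{left} the expected boson number in the cutoff ground
states increases to $\NN$. It therefore diverges exactly when $H$ has no ground state, and this is not implied by
$\|\hat h/\omega\|\to\infty$, even at arbitrarily large coupling. We have not determined the numerical value of
$\ac$ or the rate at which $\NN$ diverges.

\end{document}
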